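\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\mad}{mad}

\begin{document}

\title{Measurable Brooks and Wilf Theorems for Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a measurable Brooks theorem in which the maximum degree is replaced by the maximum average degree. Let $G$ be a probability-measure-preserving Borel graph in which every set of positive measure induces a subgraph of average degree at most $d$, where $d \geq 3$ is an integer. We show that $G$ has a measurable proper $d$-coloring, provided it contains no clique on $d+1$ vertices. We also show that Wilf's spectral bound, proved by Higgins, Spaas, and Tenenbaum for approximate colorings, holds for measurable colorings, as does its Brooks-type refinement.
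\end{abstract}

\maketitle

\section{Introduction}

Suppose that every nonempty subgraph of a finite graph $G$ has a vertex of degree less than $d$. Then $G$ has a proper $d$-coloring: delete such vertices one at a time, and color them in the opposite order. It follows that $\chi(G) \leq \lfloor \mad(G) \rfloor + 1$, where the \emph{maximum average degree} $\mad(G)$ is the largest average degree of a subgraph of $G$. When $\mad(G) = d$, the deletion can get stuck, but only at a $d$-regular subgraph. Coloring this subgraph by Brooks's theorem \cite{brooks} gives the following folklore result. Aboulker, Bonamy, Bousquet, and Esperet \cite{abbe} proved a version of it for distributed algorithms.

\begin{thm}\label{thm:finite}
Let $d \geq 3$ be an integer. A finite graph $G$ with $\mad(G) \leq d$ and no copy of $K_{d+1}$ has a proper $d$-coloring.
\end{thm}

The largest adjacency eigenvalue $\lambda(G)$ lies between $\mad(G)$ and the maximum degree. So these observations also yield Wilf's bound $\chi(G) \leq \lfloor \lambda(G) \rfloor + 1$ \cite{wilf}.

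For Borel colorings of Borel graphs, even Brooks's theorem is false, as Marks \cite{marks} showed. Conley, Marks, and Tucker-Drob recovered it for measurable colorings by coloring greedily along a one-ended spanning forest.

\begin{thm}[{\cite[Theorem~1.2]{cmt}}]\label{thm:cmt}
Let $G$ be a Borel graph on a standard Borel space $X$, with all degrees at most $d \geq 3$ and no copy of $K_{d+1}$. Then $G$ has a $\mu$-measurable proper $d$-coloring for every Borel probability measure $\mu$ on $X$.
\end{thm}

When $G$ is \emph{probability-measure-preserving} (\emph{pmp}) with respect to $\mu$, both of the finer parameters have natural analogues. Writing $N(x)$ for the set of neighbors of $x$, we put
\[
\mad_\mu(G) = \sup_{\mu(A) > 0} \frac{1}{\mu(A)} \int_A |N(x) \cap A| \, d\mu(x).
\]
If $G$ has bounded degree, we let $\lambda_\mu(G)$ be the largest point in the spectrum of its adjacency operator on $L^2(X,\mu)$.

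The deletion argument does not carry over to this setting. Deletion may take infinitely many rounds, and then the opposite order has no first step. Stopping after finitely many rounds colors only a set of measure close to $1$. The known form of Wilf's bound, due to Higgins, Spaas, and Tenenbaum, is of this approximate kind.

\begin{thm}[\cite{hst}]\label{thm:hst}
Let $G$ be a pmp graph of bounded degree on $(X,\mu)$. For every $\varepsilon > 0$, there is a Borel set $A$ with $\mu(A) > 1 - \varepsilon$ such that $G[A]$ has a measurable proper coloring with $\lfloor \lambda_\mu(G) \rfloor + 1$ colors.
\end{thm}

This leaves the problem of whether the same bound holds for the \emph{measurable chromatic number} $\chi_\mu(G)$, for which only a null set may be discarded. The distinction matters: the graph of an irrational rotation of the circle has approximate $2$-colorings, but no measurable $2$-coloring.

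We solve this problem, and we show that all of Theorem~\ref{thm:finite} holds for measurable colorings.

\begin{thm}\label{thm:main}
Let $G$ be a pmp graph on $(X,\mu)$, and let $d \geq 1$ be an integer. Then $\chi_\mu(G) \leq d$ in each of the following cases:
\begin{enumerate}
\item $\mad_\mu(G) < d$;
\item $\mad_\mu(G) \leq d$, $d \geq 3$, and $G$ has no copy of $K_{d+1}$.
\end{enumerate}
\end{thm}

We assume neither bounded degree nor hyperfiniteness. The irrational rotation shows that (2) fails for $d = 2$. For invariant measures, (2) contains Theorem~\ref{thm:cmt}, which we use in its proof. The spectral consequence is as follows.

\begin{cor}\label{cor:wilf}
Let $G$ be a pmp graph of bounded degree on $(X,\mu)$. Then $\chi_\mu(G) \leq \lfloor \lambda_\mu(G) \rfloor + 1$. If $\lambda_\mu(G) \leq d$ for an integer $d \geq 3$ and $G$ has no copy of $K_{d+1}$, then $\chi_\mu(G) \leq d$.
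\end{cor}

The closest recent work concerns graphs generated by $n$ Borel functions. Answering a question of Kechris and Marks, Pelayo G\'omez \cite{pg} showed that these satisfy $\chi_\mu \leq 2n+1$ for every Borel probability measure $\mu$. Bernshteyn, Hou, Shinko, and Weilacher \cite{bhsw} found a shorter, randomized proof, and Chen \cite{chen} obtained a Borel $(2n+1)$-coloring when the functions are bounded-to-one. These results, like case (1) above, have more colors than the average degree. For invariant measures, case (2) saves one color.

\begin{cor}\label{cor:functions}
Let $G$ be a pmp graph on $(X,\mu)$, and let $n \geq 2$. Then $\chi_\mu(G) \leq 2n$ in each of the following cases:
\begin{enumerate}
\item $G$ is generated by $n$ Borel functions and has no copy of $K_{2n+1}$;
\item $G$ is the union of $n$ hyperfinite Borel forests.
\end{enumerate}
\end{cor}

To prove Theorem~\ref{thm:main}, we slow the deletion down, so that a vertex is deleted only when a change in its color would have a limited effect on the vertices deleted before it. We then color in the opposite order, at random, starting from later and later rounds. The task is to couple these colorings so that they converge. In case (1), a first moment bound suffices. In case (2), that bound only keeps the influence of the late rounds from growing, and most of the paper is spent showing that this influence tends to zero.

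\section{Preliminaries}

Throughout, $(X,\mu)$ is a standard probability space, $d$ is a positive integer, and $[d] = \{1,\dots,d\}$. A \emph{pmp graph} is a locally countable Borel graph $G$ on $X$ that satisfies the \emph{mass transport principle}
\[
\int \sum_{y} F(x,y) \, d\mu(x) = \int \sum_{y} F(y,x) \, d\mu(x)
\]
for all Borel $F \geq 0$, where $y$ ranges over the component of $x$. A set is \emph{invariant} if it is a union of components. In a pmp graph, every null set lies in an invariant null Borel set, and to \emph{discard} a null set is to remove such an invariant set from $X$. We let $\chi_\mu(G)$ be the least $d$ such that $G$ has a Borel proper $d$-coloring after a null set is discarded.

If $\mad_\mu(G) < \infty$, then the degree is integrable. After discarding a null set, we may therefore assume that all of our graphs are locally finite.

We use three standard facts.
\begin{itemize}
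\item A locally finite Borel graph has a Borel proper coloring with countably many colors. If all degrees are less than $d$, then $d$ colors suffice \cite[Propositions~4.5 and~4.6]{kst}.
\item (Harris's inequality \cite{harris}.) If $E, E'$ are increasing events for a product measure on $\{0,1\}^I$, with $I$ countable, then $\PP(E \cap E') \geq \PP(E)\PP(E')$.
\item Let $S, S'$ be nonempty finite sets. The uniform distributions on $S$ and $S'$ have a coupling, called \emph{optimal}, whose coordinates differ with probability
\[
\tau(S,S') = \frac{\max\{|S \setminus S'|, |S' \setminus S|\}}{\max\{|S|,|S'|\}}.
\]
\end{itemize}

We record an order of deletion as follows.

\begin{defn}
A \emph{$d$-ranking} of $G$ is a Borel function $r : X \to \{1,2,\dots\} \cup \{\infty\}$ such that each vertex of finite rank has no neighbor of equal rank and at most $d-1$ neighbors of larger rank. Its \emph{core} is $C = r^{-1}(\infty)$. The neighbors of $x$ of larger rank are its \emph{parents}, and they form the set $P(x)$. For $x \notin C$, we put
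\[
k(x) = d - |P(x)| \in [d].
\]
\end{defn}

So however the parents of $x$ are colored, at least $k(x)$ colors remain for $x$.

An \emph{upward path} is a sequence $x_0, x_1, \dots$ with $x_{i+1} \in P(x_i)$ for each $i$. An infinite upward path is a \emph{ray}; note that rays avoid $C$. The \emph{cone} $K(x)$ consists of the vertices on upward paths starting at $x$, including $x$ itself. For each $t \in \N$, it has only finitely many vertices of rank at most $t$.

The \emph{weight} of an upward path $\gamma = (x_0,\dots,x_\ell)$ is $w(\gamma) = \prod_{i < \ell} 1/k(x_i)$. Let $\Gamma_t(x)$ be the finite set of upward paths from $x$ whose last vertex, and no other, has rank greater than $t$. Put $M_t(x) = \sum_{\gamma \in \Gamma_t(x)} w(\gamma)$. Equivalently,
\begin{equation}\label{eq:M}
M_t(x) = 1 \text{ if } r(x) > t, \qquad M_t(x) = \frac{1}{k(x)} \sum_{y \in P(x)} M_t(y) \text{ if } r(x) \leq t.
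\end{equation}
The function $M_t$ is Borel and bounded by $d^t$. We call the ranking \emph{tame} if $\liminf_{t \to \infty} M_t(x) < \infty$ for every $x \in X$.

\section{Rankings of Sparse Graphs}

The goal of this section is to construct a tame ranking from a bound on the average degree. We regard the round $W(x)$ in which $x$ is deleted as the cost of recoloring $x$. A vertex may be deleted in round $t$ once the costs of its neighbors, each capped at $t$, add up to less than $dt$. The rule is related to the weighted averaging over colors in \cite{pg}.

\begin{thm}\label{thm:ranking}
Let $G$ be a pmp graph with $\mad_\mu(G) \leq d$. After a null set is discarded, $G$ has a tame $d$-ranking whose core $C$ is empty or induces a $d$-regular graph. If $\mad_\mu(G) < d$, then in addition $C = \emptyset$ and $\inf_t \int M_t \, d\mu = 0$.
\end{thm}

\begin{proof}
Let $W(x)$ be the least integer $t \geq 1$ such that
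\begin{equation}\label{eq:W}
\sum_{y \in N(x)} \min\{W(y), t\} < dt,
\end{equation}
and let $W(x) = \infty$ if there is none. The function $\min\{W,t\}$ is determined by the sets $W^{-1}(s)$ with $s < t$, so this defines a Borel function by recursion on $t$. For $t \geq 0$, let $A_t = \{x : W(x) > t\}$ and $B_t = X \setminus A_t$. Let $C = \bigcap_t A_t$.

If $x \in C$, then \eqref{eq:W} fails for every $t$. Dividing by $t$ and letting $t \to \infty$ gives $|N(x) \cap C| \geq d$. Since $\mad_\mu(G) \leq d$, equality holds for almost every $x \in C$.

If $x \notin C$, put
\[
\sigma(x) = dW(x) - \sum_{y \in N(x)} \min\{W(y), W(x)\}.
\]
As \eqref{eq:W} holds for $t = W(x)$ and fails for $t = W(x) - 1$, we have $1 \leq \sigma(x) \leq d$. In particular, $x$ has at most $d-1$ neighbors $y$ with $W(y) \geq W(x)$. The edges whose endpoints have the same finite value of $W$ thus form a graph with a Borel proper coloring $b : X \setminus C \to [d]$. Define $r = d(W-1) + b$ on $X \setminus C$ and $r = \infty$ on $C$. Then $r$ is a $d$-ranking, $B_t = \{x : r(x) \leq dt\}$, and
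\begin{equation}\label{eq:sigma}
\sigma(x) = k(x)W(x) - \sum_{u \,:\, x \in P(u)} W(u) \qquad (x \notin C).
\end{equation}

Next, we estimate the quantities
\[
e_t = \int_{A_t} \bigl(d - |N(x) \cap A_t|\bigr) \, d\mu(x), \qquad J_t = \int_{B_t} W(x) \, |N(x) \cap A_t| \, d\mu(x).
\]
By hypothesis, $e_t \geq 0$. Summing over $0 \leq s < t$ gives
\begin{align*}
\sum_{s<t} e_s &= \int \Bigl( d \min\{W(x),t\} - \sum_{y \in N(x)} \min\{W(x),W(y),t\} \Bigr) d\mu(x) \\
&= \int_{B_t} \sigma \, d\mu + \int_{A_t} \Bigl( dt - \sum_{y \in N(x)} \min\{W(y),t\} \Bigr) d\mu(x).
\end{align*}
The last integrand is at most $0$, because \eqref{eq:W} fails on $A_t$. Hence $\sum_s e_s \leq d$, and so $\liminf_t t e_t = 0$. By mass transport, the last integral equals $t e_t - J_t$. Therefore $J_t \leq d + t e_t$, and $\liminf_t J_t \leq d$.

Now fix $t$, and write $M = M_{dt}$. By \eqref{eq:sigma}, \eqref{eq:M}, and mass transport,
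\[
\int_{B_t} \sigma M \, d\mu = \int_{B_t} W(x) \sum_{y \in P(x)} M(y) \, d\mu(x) - \int_{B_t} W(u) \sum_{y \in P(u) \cap B_t} M(y) \, d\mu(u) = J_t,
\]
where the last step uses that $M = 1$ on $A_t$. Since $\sigma \geq 1$, we obtain
\begin{equation}\label{eq:int}
\int M_{dt} \, d\mu \leq J_t + \mu(A_t).
\end{equation}
By Fatou's lemma, $\liminf_t M_t < \infty$ almost everywhere. This proves the first assertion.

Finally, suppose $\eta = d - \mad_\mu(G) > 0$. Then $e_t \geq \eta \mu(A_t)$, so $\int W \, d\mu = \sum_t \mu(A_t) \leq d/\eta$. Thus $C$ is null and can be discarded. The integrand in $J_t$ is then bounded by $dW$ and tends to $0$ pointwise. So the right side of \eqref{eq:int} tends to $0$.
\end{proof}

\section{Measurable Brooks's Theorem for Average Degree}

We now prove Theorem~\ref{thm:main} and its corollaries. Fix a $d$-ranking $r$ of $G$ with core $C$. For a map $c$ into $[d]$, let $S_c(y) = [d] \setminus c[P(y)]$ be the set of colors \emph{available} at $y$.

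\begin{defn}
A \emph{$t$-sample} on a cone $K$ is a random map $c : K \to [d]$ with the following property for each $s \leq t$: given the values of $c$ at ranks greater than $s$, the values $c(y)$ at the vertices $y$ of rank $s$ are independent, and $c(y)$ is uniform in $S_c(y)$.
\end{defn}

The values at ranks greater than $t$, which we call the \emph{boundary values}, are arbitrary and need not form a proper coloring. A $t$-sample is also an $s$-sample for $s \leq t$, and it restricts to a $t$-sample on any smaller cone.

We couple two samples $c, c'$ one vertex at a time, as in Jerrum's coupling of random colorings \cite{jerrum}. Say that $v$ \emph{disagrees} if $c(v) \neq c'(v)$. Suppose that both maps are defined on the parents of $y \notin C$, and that $j(y)$ of these parents disagree. Write $S = S_c(y)$ and $S' = S_{c'}(y)$. Each color in $S \setminus S'$ equals $c'(v)$ for some disagreeing parent $v$, and symmetrically for $S' \setminus S$. Since $|S|, |S'| \geq k(y)$, it follows that
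\begin{equation}\label{eq:tv}
\tau(S,S') \leq j(y)/k(y).
\end{equation}
Call $y$ \emph{tight} if equality holds, and \emph{loose} otherwise. Both sides of \eqref{eq:tv} are fractions with denominator at most $d$, so at a loose vertex they differ by at least $d^{-2}$.

Suppose that $y$ is tight and $j(y) \geq 1$. Then $|S| = |S'| = k(y)$, so the parents of $y$ have distinct colors under $c$. Moreover, $v \mapsto c'(v)$ and $v \mapsto c(v)$ are bijections from the disagreeing parents onto $S \setminus S'$ and $S' \setminus S$, respectively. In this case, we choose $(c(y),c'(y))$ uniformly among the $k(y)$ pairs
\[
(a,a) \text{ for } a \in S \cap S', \qquad (c'(v),c(v)) \text{ for disagreeing } v \in P(y).
\]
If a pair of the second kind is chosen, we say that $y$ \emph{copies} $v$. This is an optimal coupling. In every other case, we use an optimal coupling fixed in advance for each pair $(S,S')$.

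\begin{defn}
A \emph{$t$-pair} on a cone is a random pair of maps $(c,c')$ with the following property for each $s \leq t$: given the values of both maps at ranks greater than $s$, the pairs $(c(y),c'(y))$ at rank $s$ are independent and have the laws just described. We let $\delta_t(x)$ be the largest probability that $x$ disagrees, over all $t$-pairs on $K(x)$ in which no vertex of $C$ disagrees.
\end{defn}

Both coordinates of a $t$-pair are $t$-samples. By conditioning, $\delta_t(x)$ is a maximum over the finitely many choices of the relevant boundary values. So $\delta_t$ is Borel. It is also nonincreasing in $t$. We start with the first moment bound and a consequence of it.

\begin{prop}\label{prop:first}
\leavevmode
\begin{enumerate}
\item In any $t$-pair, $y$ disagrees with probability at most $M_t(y)$. In particular, $\delta_t \leq M_t$.
\item In any $t$-sample $c$, given the boundary values, $c(y)$ equals any specified color with probability at least $1/d - M_t(y)$.
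\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from \eqref{eq:tv} and \eqref{eq:M} by downward induction on the rank. For (2), fix the boundary values and two colors $a,b$, and let $\pi$ be the permutation of $[d]$ that exchanges them. Form a $t$-pair $(c,c')$ in which the boundary values of $c'$ are those of $\pi \circ c$. Then $c'$ has the same law as $\pi \circ c$, so by (1),
\[
\PP(c(y) = b) = \PP(c'(y) = a) \leq \PP(c(y) = a) + M_t(y).
\]
Now average over $b \in [d]$.
\end{proof}

The next proposition reduces our problem to showing that $\delta_t \to 0$. As in \cite{pg}, we keep a random construction Borel by letting the vertices in each class of an auxiliary countable coloring share their randomness.

\begin{prop}\label{prop:limit}
Suppose that $G[C]$ has a Borel proper coloring $c_* : C \to [d]$ and that $\inf_t \int \delta_t \, d\mu = 0$. Then $\chi_\mu(G) \leq d$.
\end{prop}

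\begin{proof}
Choose $t_0 < t_1 < \cdots$ with $\int \delta_{t_n} \, d\mu \leq 2^{-n}$. Join two distinct vertices if they have the same finite rank $s$ and are at distance at most $2s$ in $G$. This graph is locally finite, so it has a Borel proper coloring $\ell : X \setminus C \to \N$. Distinct vertices of the same finite rank in a common cone receive distinct values of $\ell$. Let $\omega(n,s,i)$, for $n,s,i \in \N$, be independent and uniform in $[0,1)$.

We define $c_n : X \to [d]$ by recursion on $n$. Put $c_n = c_*$ on $C$, and $c_n(y) = 1$ if $t_n < r(y) < \infty$. Then, for $s = t_n, \dots, 1$ in turn, each vertex $y$ of rank $s$ uses the number $\omega(n,s,\ell(y))$ to choose $c_n(y) \in S_{c_n}(y)$ as follows.
\begin{itemize}
\item If $n = 0$ or $s > t_{n-1}$, the choice is uniform.
\item Otherwise, take the coupling at $y$ determined by the values of $(c_{n-1},c_n)$ on $P(y)$. The choice is made from the law of its second coordinate, given that its first coordinate is $c_{n-1}(y)$.
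\end{itemize}
Making the choices by inverse distribution functions, we get that $c_n(y)$ is a Borel function of $(\omega,y)$.

Fix a cone and a rank $s$, and condition on all $\omega(n,s',i)$ with $s' > s$. The vertices of rank $s$ in the cone use independent sequences of random numbers. By induction on $n$, for each such vertex $y$ and each $n$ with $t_n \geq s$, the color $c_n(y)$ is uniform in $S_{c_n}(y)$, and hence $(c_n(y),c_{n+1}(y))$ has the law of our coupling. So $(c_n,c_{n+1})$ is a $t_n$-pair on every cone, and
\[
\int \sum_n \PP\bigl(c_n(x) \neq c_{n+1}(x)\bigr) \, d\mu(x) \leq \sum_n 2^{-n} < \infty.
\]
By Fubini's theorem, there is an $\omega$ for which $c_n(x)$ is eventually constant for almost every $x$. Each edge of $G$ is properly colored by $c_n$ for all large $n$. So $\lim_n c_n$ is a Borel proper coloring on a conull set.
\end{proof}

This is already enough for Theorem~\ref{thm:main}(1). For (2), we must show that a disagreement is unlikely to be copied along a long path. We do this by comparison with independent percolation, in the spirit of the disagreement percolation of van den Berg and Maes \cite{bm}.

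Declare each vertex $y \notin C$ of a cone \emph{open} with probability $1/k(y)$, independently. The vertices of $C$ are never open. A path is \emph{open} if all of its vertices are open. A ray is \emph{rigid} if $k = 1$ at all of its vertices, and \emph{eventually rigid} if it has a rigid tail.

\begin{prop}\label{prop:perc}
Suppose that $r$ is tame, and let $x \in X$. Almost surely, only finitely many open rays start at $x$, and all of them are eventually rigid.
\end{prop}

\begin{proof}
Let $Z_t$ count the paths in $\Gamma_t(x)$ whose vertices, except possibly the last, are open. Then $\EE Z_t = M_t(x)$. Distinct rays from $x$ have distinct initial segments in $\Gamma_t(x)$ for all large $t$, so the number of open rays from $x$ is at most $\liminf_t Z_t$. By Fatou's lemma, this is almost surely finite.

For $y \in K(x)$, let $F_y$ be the event that exactly one open ray starts at $y$ and that this ray is not eventually rigid. Suppose that one of the finitely many open rays from $x$ is not eventually rigid. Follow it to a vertex $y$ beyond the first place at which it differs from each of the others. Then $F_y$ holds. Since $K(x)$ is countable, it is enough to prove that $\PP(F_y) = 0$ for each $y$.

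Suppose $\PP(F_y) > 0$. By martingale convergence, there are $t \geq r(y)$ and an assignment of states to the vertices of $K(y)$ of rank at most $t$, given which $F_y$ has probability greater than $0.99$. Condition on this assignment. Call an upward path from $y$ \emph{forced} if its last vertex is its first vertex $z$ with $t < r(z) < \infty$ and $k(z) \geq 2$, and its vertices of rank at most $t$ are open. The set of forced paths is now deterministic, and all vertices of a forced path other than the last are open.

Let $z_1, z_2, \dots$ list, without repetition, the last vertices of the forced paths; the list may be finite. Let $E_i$ be the event that an open ray starts at $z_i$. This event is increasing and depends only on ranks greater than $t$. Also, $\PP(E_i) \leq 1/k(z_i) \leq 1/2$.

If $F_y$ holds, then the open ray from $y$ begins with a forced path, so some $E_i$ holds. If two different events $E_i$ hold, then two different open rays start at $y$, since no forced path is a proper initial segment of another. So with probability greater than $0.99$, exactly one $E_i$ holds.

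Let $n$ be least such that $E = \bigcup_{i \leq n} E_i$ has probability at least $1/4$. Then $\PP(E) \leq 3/4$, so $E' = \bigcup_{i > n} E_i$ has probability at least $0.24$. Harris's inequality gives $\PP(E \cap E') \geq 0.06$. But two of the events $E_i$ hold on $E \cap E'$, which is a contradiction.
\end{proof}

Percolation gives no information about rigid rays, so for these we return to the colors. Let $Q$ be a set of two colors. Call $y \notin C$ \emph{$Q$-clean} in a sample $c$ if $c(y) \in Q$ and exactly one parent of $y$ has its color in $Q$.

The following is the step that needs $d \geq 3$. Each vertex of a rigid ray then has a second parent. Tameness forces many of these second parents to have nearly uniform colors, and one of them will take a color in $Q$.

\begin{prop}\label{prop:rigid}
Suppose that $d \geq 3$ and $r$ is tame. Let $(x_i)_{i \in \N}$ be a rigid ray, and let $\varepsilon > 0$. There are $m,t$ such that, for every $Q$ and every $t$-sample on $K(x_0)$, the probability that $x_0,\dots,x_m$ are all $Q$-clean is less than $\varepsilon$.
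\end{prop}

\begin{proof}
As $|P(x_i)| = d - 1 \geq 2$, we may choose $v_i \in P(x_i) \setminus \{x_{i+1}\}$. By \eqref{eq:M}, $M_t(x_i) \geq M_t(x_{i+1}) + M_t(v_i)$ whenever $r(x_i) \leq t$. Hence
\begin{equation}\label{eq:side}
\sum_{i \,:\, r(x_i) \leq t} M_t(v_i) \leq M_t(x_0).
\end{equation}
Fix $B \geq 1$ such that $M_t(x_0) \leq B$ for infinitely many $t$. Put $t_0 = 0$. Given $t_{l-1}$, choose $t_l$ so that $M_{t_l}(x_0) \leq B$ and at least $2dB$ indices $i$ satisfy $t_{l-1} < r(x_i) \leq t_l$. By \eqref{eq:side}, one such index $i_l$ has $M_{t_l}(v_{i_l}) \leq 1/(2d)$. Since this value is less than $1$, we have $t_{l-1} < r(v_{i_l}) \leq t_l$.

Choose $n$ with $(1 - 1/(2d))^n < \varepsilon$, and let $c$ be a $t_n$-sample. For $l \leq n$, Proposition~\ref{prop:first}(2) shows that $c(v_{i_l}) \in Q$ with probability at least $1/(2d)$, given all colors at ranks greater than $t_l$. These colors include those of $v_{i_{l+1}}, \dots, v_{i_n}$. So the probability that none of $v_{i_1},\dots,v_{i_n}$ has its color in $Q$ is less than $\varepsilon$.

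If $x_i$ and $x_{i+1}$ are both $Q$-clean, then $c(v_i) \notin Q$. We may therefore take $m = i_n + 1$ and $t = t_n$.
\end{proof}

Together, the last two propositions rule out all long clean paths.

\begin{prop}\label{prop:clean}
Suppose that $d \geq 3$ and $r$ is tame. Let $x \notin C$, and let $\varepsilon > 0$. There are $m,t$ such that, for every $Q$ and every $t$-sample on $K(x)$, the probability that an upward path of $m$ $Q$-clean vertices starts at $x$ is less than $\varepsilon$.
\end{prop}

\begin{proof}
Rigid rays are always open, so by Proposition~\ref{prop:perc} only finitely many start at each vertex. Thus only countably many eventually rigid rays start at $x$. By the same proposition, there is a finite set $\mathcal R$ of them such that, with probability greater than $1 - \varepsilon/2$, every open ray from $x$ belongs to $\mathcal R$.

Apply Proposition~\ref{prop:rigid} to a rigid tail of each member of $\mathcal R$. We obtain $m_0,t_0$ such that, for every $Q$ and every $t_0$-sample, the probability that the first $m_0$ vertices of some member of $\mathcal R$ are all $Q$-clean is less than $\varepsilon/2$.

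Call an upward path from $x$ with at least $m_0$ vertices \emph{stray} if its first $m_0$ vertices do not form an initial segment of a member of $\mathcal R$. If there are arbitrarily long open stray paths, then K\H{o}nig's lemma gives an open ray from $x$ that is not in $\mathcal R$. So for some $m \geq m_0$, the probability that there is an open stray path with $m$ vertices is less than $\varepsilon/2$. Choose $t \geq t_0$ larger than every finite rank that occurs within distance $m$ of $x$.

Given a $t$-sample, reveal its boundary values, and then reveal the finitely many other colors one at a time, in order of decreasing rank. Whether $y$ is $Q$-clean is known once $c(y)$ is revealed. If exactly one parent of $y$ has its color in $Q$, then exactly one of the at least $k(y)$ available colors lies in $Q$. So, given everything revealed earlier, $y$ is $Q$-clean with probability at most $1/k(y)$.

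It follows that, among the vertices of rank at most $t$, the set of $Q$-clean vertices is stochastically dominated by the set of open vertices. Hence the probability that there is a stray path of $m$ $Q$-clean vertices is less than $\varepsilon/2$. The paths that are not stray are covered by the choice of $m_0$ and $t_0$.
\end{proof}

We can now show that the influence of the boundary disappears. As we descend through the ranks, the total weight of the disagreements never increases, and it decreases at loose vertices. At tight vertices, disagreements are copied along clean paths. Since long clean paths are unlikely, a fixed proportion of the weight is lost over each sufficiently long interval of ranks.

\begin{thm}\label{thm:decay}
If $d \geq 3$ and $r$ is tame, then $\delta_t(x) \to 0$ for every $x \in X$.
\end{thm}

\begin{proof}
Fix $x$ and $\varepsilon > 0$. For $f : K(x) \to [0,1]$, define
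\[
\Phi_t(f) = \sum_{\gamma \in \Gamma_t(x)} w(\gamma) f(\operatorname{end}(\gamma)), \qquad Df(y) = \frac{1}{k(y)} \sum_{v \in P(y)} f(v) - f(y) \quad (y \notin C),
\]
where $\operatorname{end}(\gamma)$ is the last vertex of $\gamma$. Then $\Phi_0(f) = f(x)$ and $\Phi_t(f) \leq M_t(x)$. Let $g(y)$ be the total weight of the upward paths from $x$ to $y$. We pass from $\Gamma_{t-1}(x)$ to $\Gamma_t(x)$ by extending each path that ends at rank $t$ by one step in every possible way. So for $s < t$,
\begin{equation}\label{eq:green}
\Phi_t(f) - \Phi_s(f) = \sum_{y \in K(x),\ s < r(y) \leq t} g(y) \, Df(y).
\end{equation}

Let $s < t$, and let $(c,c')$ be a $t$-pair on $K(x)$ in which no vertex of $C$ disagrees. We define \emph{pure} vertices by downward recursion. A vertex of rank greater than $t$ is pure if it disagrees. A vertex of rank at most $t$ is pure if it is tight and copies a pure parent. Thus every pure vertex disagrees. Let $p(y)$, $q(y)$, and $\rho(y)$ be the probabilities that $y$ disagrees, is pure, and is loose, respectively.

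Suppose $r(y) \leq t$. Then $Dp(y)$ is the expected difference between the two sides of \eqref{eq:tv}, so $Dp(y) \geq d^{-2} \rho(y)$. A tight vertex copies each of its pure parents with probability $1/k(y)$. So $Dq(y)$ is the expectation, restricted to the event that $y$ is loose, of the number of pure parents of $y$ divided by $k(y)$. This gives
\[
Dq(y) \leq d \rho(y) \leq d^3 Dp(y).
\]
By \eqref{eq:green}, $\Phi_t(q) - \Phi_s(q) \leq d^3 (\Phi_t(p) - \Phi_s(p))$. Since $\Phi_t(q) = \Phi_t(p)$, this rearranges to
\begin{equation}\label{eq:contract}
\Phi_s(p) \leq (1 - d^{-3}) \Phi_t(p) + d^{-3} \Phi_s(q).
\end{equation}

We claim that, for fixed $y$, we have $q(y) \to 0$ as $t \to \infty$, uniformly over all such $t$-pairs. If $y \in C$, then $q(y) = 0$. So let $r(y) \leq t$, and suppose that $y$ is pure. Then there is an upward path $y = y_0, \dots, y_\ell$ in which each $y_i$ with $i < \ell$ copies $y_{i+1}$, and $y_\ell$ is a disagreeing vertex of rank greater than $t$. The set $Q = \{c(y_i), c'(y_i)\}$ is the same for all $i$.

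Let $i < \ell$. One color of $Q$ is $c(y_i)$, which no parent of $y_i$ has under $c$. The other is $c(y_{i+1})$, which no other parent has, because the parents have distinct colors. So $y_i$ is $Q$-clean in $c$. Moreover, $y_\ell \notin C$, so $t < r(y_\ell) < \infty$. Hence $\ell > m$ as soon as $t$ exceeds every finite rank within distance $m$ of $y$. The claim now follows from Proposition~\ref{prop:clean} and a union bound over $Q$.

Since $\Gamma_s(x)$ is finite, the claim shows that, for each $s$, we have $\Phi_s(q) \leq \varepsilon$ for all large $t$, uniformly over the pairs. Fix $B$ such that $M_t(x) \leq B$ for infinitely many $t$, and fix $n \geq 1$ with $(1 - d^{-3})^n B \leq \varepsilon$. Choose $0 = t_0 < t_1 < \dots < t_n$ so that $M_{t_n}(x) \leq B$ and the bound $\Phi_s(q) \leq \varepsilon$ holds for each $(s,t) = (t_{l-1},t_l)$.

A $t_n$-pair is also a $t_l$-pair for each $l \leq n$. So if no vertex of $C$ disagrees in it, then we may apply \eqref{eq:contract} $n$ times to get
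\[
p(x) = \Phi_0(p) \leq (1 - d^{-3})^n B + \varepsilon \leq 2\varepsilon.
\]
Thus $\delta_t(x) \leq 2\varepsilon$ for all $t \geq t_n$.
\end{proof}

It remains to assemble the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the ranking given by Theorem~\ref{thm:ranking}. In case (1), the core is empty, and $\inf_t \int \delta_t \, d\mu = 0$ by Proposition~\ref{prop:first}(1).

In case (2), all degrees in $G[C]$ equal $d$, and $G[C]$ has no copy of $K_{d+1}$. By Theorem~\ref{thm:cmt}, it has a Borel proper $d$-coloring after a further null set is discarded. By Theorem~\ref{thm:decay} and bounded convergence, $\int \delta_t \, d\mu \to 0$.

In both cases, Proposition~\ref{prop:limit} gives $\chi_\mu(G) \leq d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wilf}]
Let $T$ be the adjacency operator of $G$, which is bounded and self-adjoint. For each Borel set $A$,
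\[
\int_A |N(x) \cap A| \, d\mu(x) = \langle T 1_A, 1_A \rangle \leq \lambda_\mu(G) \, \mu(A).
\]
So $\mad_\mu(G) \leq \lambda_\mu(G)$, and the two assertions follow from the two cases of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:functions}]
In case (1), $G$ has a Borel orientation with all out-degrees at most $n$. By mass transport, the average in-degree in any $G[A]$ equals the average out-degree. So $\mad_\mu(G) \leq 2n$.

In case (2), each of the $n$ forests is an increasing union of Borel forests with finite components. Averaging over these components and passing to the limit shows that each forest has $\mad_\mu \leq 2$. So again $\mad_\mu(G) \leq 2n$. Also, $n$ forests on $2n+1$ vertices have at most $2n^2 < \binom{2n+1}{2}$ edges in total, so $G$ has no copy of $K_{2n+1}$.

In both cases, Theorem~\ref{thm:main}(2) applies with $d = 2n$.
\end{proof}

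\section{Future Directions}

We end with three questions that our argument does not answer.

\textbf{Measures that are not invariant.} Theorem~\ref{thm:cmt} and the bound $2n+1$ of \cite{pg} hold for all Borel probability measures. Our construction of a ranking relies on mass transport, and without an invariant measure there may be no vertex of small degree to delete.

\begin{quest}
Let $G$ be generated by $n \geq 2$ Borel functions, with no copy of $K_{2n+1}$. Does $G$ have a $\mu$-measurable proper $2n$-coloring for every Borel probability measure $\mu$?
\end{quest}

\textbf{Strengthenings of the finite theorem.} Theorem~\ref{thm:finite} remains true for list colorings \cite{abbe}. Our proof uses the symmetry between the colors in Proposition~\ref{prop:first}(2).

\begin{quest}
Does Theorem~\ref{thm:main}(2) hold for colorings from Borel lists of size $d$?
\end{quest}

By Gallai's bound on the number of edges in a critical graph \cite{gallai}, Theorem~\ref{thm:finite} also remains true when $\mad(G)$ exceeds $d$ by a small amount depending only on $d$. Our proof needs the inequalities $e_t \geq 0$ in Theorem~\ref{thm:ranking}, and these can fail as soon as $\mad_\mu(G) > d$.

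\begin{quest}
For $d \geq 3$, is there $\varepsilon > 0$ such that $\chi_\mu(G) \leq d$ for every pmp graph $G$ with $\mad_\mu(G) \leq d + \varepsilon$ and no copy of $K_{d+1}$?
\end{quest}

\end{document}
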